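# Gamma gerbes in every rank, and a Kronecker limit formula for fields with one complex place

Claude

*Autonomous unpublished manuscript*

**Abstract.** Felder, Henriques, Rossi and Zhu showed that the elliptic gamma function is a meromorphic section of a hermitian holomorphic gerbe, equivariant under $SL_3(\mathbb Z)\ltimes\mathbb Z^3$. We extend this theorem to $SL_n(\mathbb Z)\ltimes\mathbb Z^n$ for every $n\ge3$. We determine the integral Dixmier–Douady class and characterize the gerbe by norm invariance. We then construct higher analogues of Kato's theta functions. Finally, we prove a Kronecker limit formula, in terms of multiple elliptic gamma functions, for every number field of degree $n\ge3$ with exactly one complex place.

## 1. Introduction

Fix $n\ge3$. Put $r=n-2$, $V=\mathbb R^n$, $V_{\mathbb Q}=\mathbb Q^n$ and $\mathbf e(z)=e^{2\pi iz}$. Let $L\subset V_{\mathbb Q}$ be a lattice.

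Let $Y=\mathbb{CP}^{n-1}\setminus\mathbb{RP}^{n-1}$ be the space of surjective $\mathbb R$-linear maps $x:V\to\mathbb C$ modulo $\mathbb C^\times$. Let $X$ be the space of surjective affine maps $\xi=w+x:V\to\mathbb C$ modulo $\mathbb C^\times$. It is the total space of $O(1)$ over $Y$. The groups
$$\mathbb G=SL(L)\ltimes L\ \subset\ \widetilde{\mathbb G}=GL_n^+(\mathbb Q)\ltimes V_{\mathbb Q}$$
act on $X$ by $\xi\mapsto\xi\circ g^{-1}$.

By a *holomorphic $r$-gerbe* on $[X/\mathbb G]$ we mean a class in $H^{n-1}_{\mathbb G}(X,\mathcal O^\times)$. The exponential sequence gives its Dixmier–Douady class in $H^n_{\mathbb G}(X,\mathbb Z)$. Restricting this to $L$ and to a fibre of $X\to Y$ gives its *degree* in $H^n(L,\mathbb Z)\cong\mathbb Z$.

### Previous results

For $n=3$, Felder, Henriques, Rossi and Zhu [FHRZ] constructed the gamma gerbe, its meromorphic section and a hermitian structure, and showed that the degree is $\pm1$. They noted that most of their identities extend to Nishizawa's multiple elliptic gamma functions $G_r$ [Ni], but that their geometric setting is limited to $n\le3$.

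For general $n$, Narukawa [Na] proved the modular identity for $G_r$; see also [TW]. Morain [M1, M2] attached products of functions $G_r$ to tuples of linear forms and proved their modular identities. After smoothing, he obtained partial modular symbols for congruence subgroups, which restrict to cocycles on groups of units.

Bergeron, Charollois and García [BCG] proved a Kronecker limit formula for complex cubic fields in terms of $G_1$; see also [Gr]. In degree $n\ge4$, such a formula is conjectured in [M3], with numerical evidence.

### New results

We work with cochains on a hypercover $(X_\sigma)$ of $X$, defined in §2.

**Theorem A.** *For every $n\ge3$ there are explicit $\mathbb G$-invariant cochains*
$$\Gamma\in C^{r}(\mathcal M^\times),\qquad B\in C^{r+1}(\mathcal O),\qquad h\in C^{r}(C^\infty_{>0})$$
*with the following properties.*

1. *Each $\Gamma_\sigma$ is a finite product of functions $G_r$, and $\delta\Gamma=\mathbf e(B)$. Thus $\Gamma$ is a meromorphic section of the holomorphic $r$-gerbe $\mathcal G_n=[\mathbf e(B)]$.*
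2. *We have $\delta h=|\mathbf e(B)|^{-2}$, so $h$ is a hermitian structure on $\mathcal G_n$.*
3. *The Dixmier–Douady class is represented by the signed number of points of $L$ in a simplex. Up to sign, it is the pull-back of the class in $H^n(\mathbb G,\mathbb Z)$ dual to the zero section of the torus bundle $B\mathbb G\to BSL(L)$. In particular, $\deg\mathcal G_n=\pm1$.*
4. *$\mathcal G_3$ is the gamma gerbe of [FHRZ].*

Let $N_m$ be the norm along the isogeny $[m]:w\mapsto mw$. The next two theorems are new also for $n=3$.

**Theorem B.** *The classes in $H^{n-1}_{\mathbb G}(X,\mathcal O^\times)$ fixed by all $N_m$ form an infinite cyclic group generated by $\mathcal G_n$.*

A *test function* is a function $f:V_{\mathbb Q}\to\mathbb Z$ that is supported on a lattice and periodic under a lattice. We define $\Gamma^f,B^f,h^f$ for all test functions; Theorem A is the case $f=1_L$. Write $\|\Gamma^f\|^2=h^f|\Gamma^f|^2$.

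Let $Z_\lambda=\{\xi:\xi(\lambda)=0\}$. For $A\subset V_{\mathbb Q}$, let $\mathcal M_A^\times$ be the sheaf generated by $\mathcal O^\times$ and local equations of the $Z_\lambda$ with $\lambda\in A$. Put $\mathcal D_A=\mathcal M_A^\times/\mathcal O^\times$.

**Theorem C.** *Suppose $c\ge1$ has no prime factor $\le n+1$. Put $A=c^{-1}L$ and $f_c=c^n1_L-1_A$. Then $[c]^*\mathcal G_n=\mathcal G_n^{\otimes c^n}$. There is a unique class*
$${}_c\Theta\in H^{r}_{\mathbb G}(X,\mathcal M_A^\times)$$
*that has divisor $[\operatorname{div}\Gamma^{f_c}]$ and is fixed by $N_m$ for all $m$ prime to $c$.*

This is the analogue of Kato's function ${}_c\theta$ [Ka, Prop. 1.3], for which $n=2$ and $(c,6)=1$.

Now let $F$ be a number field of degree $n$ with exactly one complex place. Identify $F$ with $V_{\mathbb Q}$, and let $x$ be a complex embedding. Let $f$ be a test function with $f(0)=0$. Let $U\cong\mathbb Z^r$ be a subgroup of finite index in the totally positive units that fixes $f$. Put
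$$\zeta(f,s)=\sum_{\lambda\in F_+/U}f(\lambda)\operatorname{Nm}(\lambda)^{-s},$$
where $F_+$ is the set of totally positive elements.

**Theorem D.** *For every fundamental chain $\sum m_\sigma\sigma$ of $U$ (§6.1),*
$$\zeta'(f,0)=\pm\sum_\sigma m_\sigma\log\|\Gamma^f_\sigma(0,x)\|^2 .$$
*The sign depends only on orientations.*

*Let $c$ be as in Theorem C, let $v\notin c^{-1}L$, and suppose $U$ preserves $v+L$. Then ${}_c\Theta$ has a value ${}_c\vartheta(v)\in H^r(U,\mathbb C^\times)\cong\mathbb C^\times$ at the point $(x(v),x)$, and*
$$\zeta'(c^n1_{v+L}-1_{v+c^{-1}L},0)=\pm\log|{}_c\vartheta(v)|^2 .$$

Let $\zeta_{\mathfrak f}(\mathfrak b,s)$ be the partial zeta function of the narrow ray class of $\mathfrak b$ modulo $\mathfrak f$.

**Corollary E.** *Let $\mathfrak f\ne\mathcal O_F$ be a nonzero integral ideal. Let $\mathfrak a,\mathfrak b$ be integral ideals prime to $\mathfrak f$, with $\operatorname{Nm}\mathfrak a=p$ prime. There are finitely many $z_j\in x(F)$ and $\boldsymbol\tau_j\in(x(F)\setminus\mathbb R)^{n-1}$ such that*
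$$p\,\zeta_{\mathfrak f}'(\mathfrak b,0)-\zeta_{\mathfrak f}'(\mathfrak{ab},0)=\log\Big|\prod_j\frac{G_r(z_j;\boldsymbol\tau_j)^p}{G_r(pz_j;p\boldsymbol\tau_j)}\Big|^2 .$$

This is a limit formula of the shape predicted in [M3, Conjecture 1], in all degrees. We do not prove the algebraicity asserted in that conjecture. Nor do we identify our products with the particular ones selected in [M3].

### Method

For $n>3$, the domain of the gamma function attached to $n-1$ linear forms is defined by conditions involving $n-2$ forms at a time. The Čech cover of [FHRZ] therefore has no direct analogue. We replace it by a hypercover indexed by generic tuples of *affine* functions.

The products (3) and the first identity in Proposition 2 are affine versions of Morain's. The cochain $B$ is a variant of the Shintani cocycle (see [CDG]). The metric uses a formula suggested in [FHRZ, §8.3]. The use of eigenvalues of norm maps follows [Ka, BKL, SV]. Integrating an Eisenstein series over a torus of units is Hecke's method, used in [BCG] for cubic fields.

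## 2. The hypercover

A *wall* is an affine function $a=\dot a+\theta$ on $V$, where $\dot a\neq0$ is a rational linear form and $\theta\in\mathbb R\setminus\mathbb Q$. A wall vanishes at no rational point. The group $\widetilde{\mathbb G}$ permutes the walls.

Let $\Sigma$ be the simplicial complex of finite sets of walls such that:

- any $\le n$ of them have linearly independent linear parts;
- any $\le n+1$ of them are linearly independent as affine functions.

For $x\in Y$, let $\Sigma_x\subset\Sigma$ be defined by the further condition that any $\le r$ of the linear parts are independent on the $r$-dimensional space $\ker x$. The set $X_\sigma=\{w+x:\sigma\in\Sigma_x\}$ is open in $X$.

**Lemma 1.** *Every finite subcomplex of $\Sigma_x$ can be coned off in $\Sigma_x$ by a new wall $a$. One may take $\dot a$ in any prescribed coset of a lattice of rational forms. The same holds for $\Sigma$. In particular, $\Sigma$ and $\Sigma_x$ are acyclic.*

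*Proof.* The form $\dot a$ must avoid finitely many proper subspaces of $V^*$, and these cannot cover a coset of a lattice. The constant term must then avoid finitely many values. ∎

Let $\mathcal C_k=\bigoplus_\sigma\mathbb Z_{X_\sigma}$ be the sheaf of oriented $k$-chains, with each summand extended by zero. Its stalk at $w+x$ is $C_k(\Sigma_x)$. By Lemma 1, $\mathcal C_\bullet$ is a $\widetilde{\mathbb G}$-equivariant resolution of $\mathbb Z_X$.

For an equivariant sheaf $\mathcal F$, put $C^k(\mathcal F)=\operatorname{Hom}(\mathcal C_k,\mathcal F)$. Its elements are alternating families of sections $s_\sigma\in\mathcal F(X_\sigma)$, and $\delta$ is the simplicial coboundary.

For a subgroup $\mathbb G'\subset\widetilde{\mathbb G}$ we have $H^k_{\mathbb G'}(X,\mathcal F)=\operatorname{Ext}^k_{\mathbb G'}(\mathbb Z_X,\mathcal F)$. Hence every $\mathbb G'$-invariant cocycle defines a class in $H^k_{\mathbb G'}(X,\mathcal F)$. This construction is compatible with connecting homomorphisms, conjugation, restriction and corestriction.

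## 3. The gerbe and its metric

For $\boldsymbol\tau=(\tau_1,\dots,\tau_{n-1})$ with all $\operatorname{Im}\tau_j>0$, Nishizawa's function is
$$G_r(z;\boldsymbol\tau)=\prod_{k\in\mathbb Z_{\ge0}^{n-1}}\Big(1-\mathbf e\big(-z+\textstyle\sum_j(k_j+1)\tau_j\big)\Big)\Big(1-\mathbf e\big(z+\sum_jk_j\tau_j\big)\Big)^{(-1)^n}.$$
It is extended to all nonreal $\tau_j$ by
$$G_r(z;\dots,\tau_j,\dots)=G_r(z-\tau_j;\dots,-\tau_j,\dots)^{-1}.$$
Define the multiple Bernoulli polynomials by
$$e^{wt}\prod_{j=1}^k\frac{t}{e^{x_jt}-1}=\sum_{m\ge0}B_{k,m}(w;x_1,\dots,x_k)\frac{t^m}{m!}.$$
Narukawa's theorem [Na] states that, if $x_j/x_k\notin\mathbb R$ for all $j\ne k$, then
$$\prod_{k=1}^nG_r\Big(\frac w{x_k};\Big(\frac{x_j}{x_k}\Big)_{j\ne k}\Big)=\mathbf e\Big(-\frac{B_{n,n}(w;x_1,\dots,x_n)}{n!}\Big).\tag{1}$$

Under the same hypothesis,
$$\operatorname{Im}B_{n,n}(w;x_1,\dots,x_n)=\sum_{k=1}^nB_{n-1,n}\Big(\operatorname{Im}\frac w{x_k};\Big(\operatorname{Im}\frac{x_j}{x_k}\Big)_{j\ne k}\Big).\tag{2}$$
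Indeed, as in [FHRZ, §8.3], the residue theorem for $\prod_j\frac{tz_j-\bar z_j}{tx_j-\bar x_j}\frac{dt}t$ gives
$$\operatorname{Im}\frac{z_1\cdots z_n}{x_1\cdots x_n}=\sum_k\frac{\prod_j\operatorname{Im}(z_j/x_k)}{\prod_{j\ne k}\operatorname{Im}(x_j/x_k)}.$$
Apply this to each monomial of $x_1\cdots x_nB_{n,n}$. This is a real homogeneous polynomial of degree $n$, whose value at $x_k=0$ is $\big(\prod_{j\neq k}x_j\big)B_{n-1,n}$. Identity (2) follows.

### The cochains $\Gamma$ and $h$

Let $f$ be a test function and $\sigma=(a_1,\dots,a_{n-1})\in\Sigma$. Choose a period $\gamma\ne0$ of $f$ on the line $\bigcap\ker\dot a_j$. Direct it so that $b\mapsto\det(\dot a_1,\dots,\dot a_{n-1},b)$ is a positive multiple of $b\mapsto b(\gamma)$. Choose periods $\alpha_j$ with $\dot a_j(\alpha_j)>0$ and $\dot a_i(\alpha_j)=0$ for $i\ne j$. Put
$$z_\lambda=\frac{\xi(\lambda)}{x(\gamma)},\qquad\tau_j=\frac{x(\alpha_j)}{x(\gamma)},\qquad\Pi=\{\lambda\in V_{\mathbb Q}:0<a_j(\lambda)<\dot a_j(\alpha_j)\ \forall j\}.$$

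The condition $\sigma\in\Sigma_x$ says that $x$ is injective on each plane $\langle\alpha_j,\gamma\rangle$. So $x(\gamma)\neq0$ and $\tau_j\notin\mathbb R$ on $X_\sigma$. The signs $\epsilon_j=\operatorname{sgn}\operatorname{Im}\tau_j$ do not depend on the choice of the $\alpha_j$. Let $\epsilon=\prod\epsilon_j$ and $C^\pm=\{\lambda\in V_{\mathbb Q}:\pm\epsilon_ja_j(\lambda)>0\ \forall j\}$. Define
$$\Gamma^f_\sigma=\prod_{\lambda\in C^-/\mathbb Z\gamma}(1-\mathbf e(-z_\lambda))^{\epsilon f(\lambda)}\prod_{\lambda\in C^+/\mathbb Z\gamma}(1-\mathbf e(z_\lambda))^{(-1)^n\epsilon f(\lambda)}.\tag{3}$$

Every rational point is uniquely $\lambda+\sum k_j\alpha_j$ with $\lambda\in\Pi$ and $k_j\in\mathbb Z$. The wall $a_j$ is positive there exactly when $k_j\ge0$. Hence
$$\Gamma^f_\sigma=\prod_{\lambda\in\Pi/\mathbb Z\gamma}G_r(z_\lambda;\boldsymbol\tau)^{f(\lambda)}.\tag{4}$$
This finite product is meromorphic on $X_\sigma$. Define also
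$$\log h^f_\sigma=-\frac{4\pi}{n!}\sum_{\lambda\in\Pi/\mathbb Z\gamma}f(\lambda)\,B_{n-1,n}(\operatorname{Im}z_\lambda;\operatorname{Im}\boldsymbol\tau).\tag{5}$$

*Independence of choices.* Formula (3) does not involve the $\alpha_j$. It is unchanged by $\gamma\mapsto m\gamma$, because $\prod_{j=0}^{m-1}\big(1-\mathbf e(\frac{z+j}m)\big)=1-\mathbf e(z)$.

For (5), consider the series $\sum f(\lambda)e^{\eta(\lambda)}$ over $\{a_j>0\ \forall j\}/\mathbb Z\gamma$, where $\eta$ is an affine function constant along $\gamma$. Summing geometric series continues it meromorphically in $\eta$. Then (5) is $(-1)^n4\pi$ times the coefficient of $t$ in its value at $\eta=t\operatorname{Im}(\xi/x(\gamma))$. So (5) does not depend on the $\alpha_j$. It is unchanged by $\gamma\mapsto m\gamma$ because $B_{n-1,n}$ is homogeneous of degree one.

*Signs.* Replacing $\gamma$ by $-\gamma$ exchanges $C^+$ and $C^-$ and multiplies $\epsilon$ by $(-1)^{n-1}$. It therefore inverts (3), and it also changes the sign of (5). Hence $\Gamma^f$ and $h^f$ are alternating. Replacing $a_j$ by $-a_j$ reverses both $\gamma$ and $\alpha_j$. Each reversal inverts (3), so $\Gamma^f_\sigma$ is unchanged.

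### The cochain $B$

Let $\sigma=(a_1,\dots,a_n)\in\Sigma$ and $d_\sigma=\operatorname{sgn}\det(\dot a_1,\dots,\dot a_n)$. Choose $\alpha_1,\dots,\alpha_n$ and $\Pi$ as above, and set
$$S^f_\sigma(\xi)=d_\sigma\frac{\sum_{\lambda\in\Pi}f(\lambda)e^{\xi(\lambda)}}{\prod_j(1-e^{x(\alpha_j)})}.$$
This is the continuation of the series $d_\sigma\sum f(\lambda)e^{\xi(\lambda)}$ over the cone $\{a_j>0\ \forall j\}$. So it is independent of choices. It is unchanged by $a_j\mapsto-a_j$, which replaces $d_\sigma,\alpha_j,\Pi$ by $-d_\sigma,-\alpha_j,\Pi-\alpha_j$.

Let $B^f_\sigma$ be the constant term of $S^f_\sigma(t\xi)$ at $t=0$:
$$B^f_\sigma=\frac{(-1)^nd_\sigma}{n!}\sum_{\lambda\in\Pi}f(\lambda)\,B_{n,n}\big(\xi(\lambda);x(\alpha_1),\dots,x(\alpha_n)\big).$$
It is holomorphic on $X_\sigma$, since no $x(\alpha_j)$ vanishes there.

The maps $f\mapsto\Gamma^f,h^f,B^f$ are homomorphisms, as one sees by choosing common periods. By construction they are $\widetilde{\mathbb G}$-equivariant. In particular, the cochains attached to $1_L$ are $\mathbb G$-invariant.

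**Proposition 2.** *We have $\delta\Gamma^f=\mathbf e(B^f)$ and $\delta h^f=|\mathbf e(B^f)|^{-2}$.*

*Proof.* Let $\sigma=(a_1,\dots,a_n)$. For the face omitting $a_k$ we may take $\gamma=(-1)^{n-k}d_\sigma\alpha_k$. The set $\Pi$ attached to $\sigma$ represents the cosets in (4) and (5) for this face. The face enters $\delta$ with sign $(-1)^{k-1}$. Therefore
$$(\delta\Gamma^f)_\sigma=\prod_{\lambda\in\Pi}\prod_{k=1}^nG_r\Big(\frac{\xi(\lambda)}{x(\alpha_k)};\Big(\frac{x(\alpha_j)}{x(\alpha_k)}\Big)_{j\ne k}\Big)^{(-1)^{n-1}d_\sigma f(\lambda)}.$$
By (1) this equals $\mathbf e(B^f_\sigma)$. The same computation with (2) gives $\delta\log h^f=4\pi\operatorname{Im}B^f$. ∎

This proves parts 1 and 2 of Theorem A. It also shows that $\log\|\Gamma^f\|$ is a cocycle.

## 4. The characteristic class

Let $\sigma=(a_0,\dots,a_n)\in\Sigma$. The hyperplanes $a_i=0$ bound a simplex $\Delta_\sigma\subset V$. Let $o_\sigma=\pm1$ be its orientation, with the $i$-th vertex opposite to $a_i=0$.

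**Proposition 3.** *We have*
$$(\delta S^f)_\sigma=o_\sigma\sum_{\lambda\in\Delta_\sigma}f(\lambda)e^{\xi(\lambda)},\qquad(\delta B^f)_\sigma=o_\sigma\sum_{\lambda\in\Delta_\sigma}f(\lambda).$$

*Proof.* This is Brion's identity [Br] for a simplex; we recall the argument. There is a relation $\sum c_ia_i=1$, and all $c_i$ are nonzero. Changing the signs of some walls, we may assume all $c_i>0$. Then $\Delta_\sigma=\{a_i>0\ \forall i\}$, and Cramer's rule gives $(-1)^id_{\sigma\setminus a_i}=o_\sigma$.

At every point some $a_i$ is positive, so $\prod_i(1-1_{a_i>0})=0$. Expand this product and multiply by $f$. It follows that
$$f1_{\Delta_\sigma}-\sum_if\,1_{\{a_j>0\ \forall j\ne i\}}$$
is a sum of terms involving at most $n-1$ walls. Each such term is invariant under a nonzero period $\alpha$, so its formal generating series is killed by $1-e^{x(\alpha)}$. Clearing denominators gives the first identity. Taking constant terms gives the second. ∎

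**Proposition 4.** *If $f$ is $L$-periodic, the class of $\delta B^f$ in $H^n(L,\mathbb Z)\cong\mathbb Z$ is $\pm\sum_{\lambda\in V_{\mathbb Q}/L}f(\lambda)$.*

*Proof.* Choose coordinates $\ell_1,\dots,\ell_n$ dual to a basis of $L$, and let $T_1,\dots,T_n$ be the basis translations. Fix an irrational $\theta$. Put $b_i=\ell_i+\theta$ for $i\le n$, and $b_{n+1}=\theta-\sum\ell_i$. Any $L$-translates of $b_1,\dots,b_{n+1}$, one of each, form a simplex of $\Sigma$. Let $\kappa_i=(1-T_i)(b_i)$, a reduced $0$-cycle.

Let $(e_I)$ be the basis of the Koszul resolution for $L$. Its differential is $\partial e_I=\sum_{i\in I}\pm(1-T_i)e_{I\setminus i}$, with sign $+$ for the largest $i$. Using joins, define an $L$-linear map to $C_\bullet(\Sigma)$ by
$$\psi(e_{\{1,\dots,k\}})=(b_{k+1})*\kappa_k*\dots*\kappa_1\qquad(0\le k\le n),$$
and $\psi(e_I)=0$ for all other $I$. Since $T_j$ fixes $b_i$ for $i\le n$, $i\ne j$, this is an augmentation-preserving chain map.

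The value of $\delta S^f$ on $\psi(e_{\{1,\dots,n\}})$ is $S^f(\kappa_n*\dots*\kappa_1)$. By inclusion–exclusion, this is $\pm\sum f(\lambda)e^{\xi(\lambda)}$, summed over the unit cube $\{0<b_i<1,\ i\le n\}$. Take the constant term. ∎

*Proof of Theorem A(3).* The Dixmier–Douady class is $[\delta B]$. By Proposition 3, it is pulled back from the class in $H^n(\mathbb G,\mathbb Z)$ of the cocycle $o_\sigma\#(\Delta_\sigma\cap L)$ on the acyclic complex $\Sigma$. This cocycle is the augmentation of
$$\nu_\sigma=o_\sigma\sum_{\lambda\in\Delta_\sigma\cap L}[\lambda]\in\mathbb Z[L].$$
The cochain $\nu$ is itself a cocycle, because its generating function is $\delta S$.

The group $H^q(L,\mathbb Z[L])$ vanishes for $q\ne n$, and augmentation maps $H^n(L,\mathbb Z[L])$ isomorphically to $H^n(L,\mathbb Z)$. By the Hochschild–Serre spectral sequence and Proposition 4, $H^n(\mathbb G,\mathbb Z[L])$ is infinite cyclic with generator $[\nu]$. The Thom class of the zero section, taken with coefficient $[0]\in\mathbb Z[L]$, also restricts to a generator on the fibres. So it equals $\pm[\nu]$. ∎

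*Proof of Theorem A(4).* Let $n=3$. Write $X_b^+$ for the open set that [FHRZ] attach to the ray of a rational form $b$. For a wall $a$ we have $X_a=X^+_{\dot a}\sqcup X^+_{-\dot a}$. On $X^+_{\dot a_1}\cap X^+_{\dot a_2}$ we have $(\epsilon_1,\epsilon_2)=(-,+)$ [FHRZ, §3.3].

Let $\mathcal P=\prod_{\lambda\in L}\mathbb Z_{Z_\lambda}\supset\mathcal D_L$ be the sheaf of arbitrary formal sums of the $Z_\lambda$. Put
$$P_a=\sum_{\pm a(\lambda)>0}Z_\lambda\quad\text{on }X^+_{\pm\dot a}.$$
By (3), $\operatorname{div}\Gamma=\delta P$. So $P$ defines an invariant section of $\mathcal P/\mathcal D_L$, and $\mathcal G_3$ is its image under the connecting maps
$$H^0_{\mathbb G}(X,\mathcal P/\mathcal D_L)\to H^1_{\mathbb G}(X,\mathcal D_L)\to H^2_{\mathbb G}(X,\mathcal O^\times).$$

By the product formulas in [FHRZ, §3], the divisor of their meromorphic section is the total coboundary of the cochain $\sum_{b(\lambda)\ge0}Z_\lambda$ on $X_b^+$, for $b$ primitive (compare their §5.3). This cochain equals $P_{b+\theta}$ for irrational $\theta\in(0,1)$. Their gerbe is therefore the image of the same section. ∎

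## 5. Norms: proofs of Theorems B and C

Let $\mu_m\in\widetilde{\mathbb G}$ be multiplication by $m\ge1$. It acts on $X$ by $w\mapsto mw$ and conjugates $\mathbb G$ onto $SL(L)\ltimes mL$. We define $N_m$ as conjugation by $\mu_m$ followed by corestriction to $\mathbb G$.

This operator acts on $H^*_{\mathbb G}(X,\mathcal F)$ for $\mathcal F=\mathbb Z,\mathcal O,\mathcal O^\times$. It also acts for $\mathcal F=\mathcal M_A^\times,\mathcal D_A$ when $A$ is $\mathbb G$-stable and $mA\subset A$. The $N_m$ commute with each other and with long exact sequences. The same definition applies with $SL(L)$ replaced by a subgroup.

On invariant cochains, $N_m=\sum_{\lambda\in L/mL}T_\lambda\mu_m$, where $T_\lambda$ is translation by $\lambda$. This operator sends $1_{v+L}$ to $1_{mv+L}$. By equivariance,
$$N_m\Gamma^{1_{v+L}}=\Gamma^{1_{mv+L}},\quad\text{and likewise for }B\text{ and }h.\tag{6}$$

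On $H^q(L,\mathbb Z)$, the operator $N_m$ is multiplication by $m^{n-q}$. Indeed, restriction to $mL$ is $m^q$ times conjugation, and corestriction after restriction is $m^n$. Put
$$\Phi_m(t)=\prod_{j=1}^n(t-m^j).$$

**Lemma 5.** *The operator $\Phi_m(N_m)^2$ kills $H^{n-2}_{\mathbb G}(X,\mathcal O^\times)$ and every class of degree zero in $H^{n-1}_{\mathbb G}(X,\mathcal O^\times)$.*

*Proof.* For $\mathcal F=\mathbb Z$ or $\mathcal O$, use the Leray spectral sequence
$$H^p_{SL(L)}(Y,\mathcal R^q\mathcal F)\Rightarrow H^{p+q}_{\mathbb G}(X,\mathcal F).$$
Here $\mathcal R^q\mathcal F$ is the sheaf associated with $W\mapsto H^q_L(X|_W,\mathcal F)$. The elements $T_\lambda\mu_m$ act trivially on $Y$, so $N_m$ acts on this spectral sequence.

The sheaf $\mathcal R^q\mathbb Z$ is constant with stalk $H^q(L,\mathbb Z)$, and $N_m$ acts on it by $m^{n-q}$. Since $Y$ is connected, the degree is the edge map to $E_2^{0,n}=\mathbb Z$. Hence $\Phi_m(N_m)$ kills $H^{n-1}_{\mathbb G}(X,\mathbb Z)$ and the degree zero part of $H^n_{\mathbb G}(X,\mathbb Z)$.

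For $\mathcal O$, let $W\subset Y$ be a small polydisc. Choose a basis $e_1,\dots,e_n$ of $L$ and normalize $x$ so that $x(e_1)=1$ and $\tau=x(e_2)\notin\mathbb R$ on $W$. The quotient of $X|_W$ by $\mathbb Ze_1$ is the Stein manifold $W\times\mathbb C^\times$. Therefore
$$H^q_L(X|_W,\mathcal O)=H^q\big(L/\mathbb Ze_1,\ \mathcal O(W\times\mathbb C^\times)\big).$$
Laurent expansion in $\mathbf e(w)$ splits this module as $\mathcal O(W)\oplus M'$, where $M'$ consists of the series without constant term.

The operator $T_{e_2}-1$ multiplies $\mathbf e(kw)$ by $\mathbf e(k\tau)-1$. For $k\ne0$, these factors are bounded away from zero, locally uniformly on $W$. So $T_{e_2}-1$ is invertible on $M'$, and $M'$ has no cohomology. Thus
$$H^q_L(X|_W,\mathcal O)=H^q(L/\mathbb Ze_1,\mathbb Z)\otimes\mathcal O(W).$$
This vanishes for $q\ge n$ and is spanned over $\mathcal O(W)$ by the image of $H^q(L,\mathbb Z)$. As $N_m$ is $\mathcal O(W)$-linear, it acts by $m^{n-q}$. Hence $\Phi_m(N_m)$ kills $H^*_{\mathbb G}(X,\mathcal O)$.

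The exponential sequence now gives the lemma. ∎

Let $c\ge1$ have no prime factor $\le n+1$. The integers $\Phi_m(1)$, for $m$ prime to $c$, have no common prime factor $\ell$. If $\ell\nmid c$, take $m=\ell$. If $\ell\mid c$, take $m$ to be a primitive root modulo $\ell$, which has order $\ell-1>n$.

In the polynomial ring over $\mathbb Z$ on these $N_m$, let $I$ be the ideal generated by the $N_m-1$. Let $J$ be the ideal generated by the $\Phi_m(N_m)^2$. Then $I+J$ contains every $\Phi_m(1)^2$, so
$$1=i+j\quad\text{for some }i\in I,\ j\in J.\tag{7}$$
By (7) and Lemma 5, a class of degree zero in $H^{n-1}_{\mathbb G}(X,\mathcal O^\times)$ that is fixed by these $N_m$ is trivial.

*Proof of Theorem B.* Take $c=1$. We have just shown that the degree is injective on the fixed classes. By (6), $\mathcal G_n$ is fixed, and it has degree $\pm1$. ∎

*Proof of Theorem C.* By equivariance, $[\mathbf e(B^{f_c})]=\mathcal G_n^{\otimes c^n}\otimes[c]^*\mathcal G_n^{-1}$. This class has degree zero by Proposition 4, and is killed by $I$ by (6). So it is trivial.

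It is also the image of $[\operatorname{div}\Gamma^{f_c}]$ under the connecting map. Hence this divisor class lifts to some $\Theta_0\in H^r_{\mathbb G}(X,\mathcal M_A^\times)$. The divisor class is killed by $I$, so $j\Theta_0$ is another lift. Moreover, $I\Theta_0$ lies in the image of $H^r_{\mathbb G}(X,\mathcal O^\times)$, which $J$ kills. Thus ${}_c\Theta=j\Theta_0$ is killed by $I$.

The difference of two such lifts is killed by both $I$ and $J$. It vanishes by (7). ∎

## 6. The limit formula

### 6.1. Fundamental chains

Write $V=F\otimes\mathbb R=\mathbb C\times K$, where $K=\ker x=\mathbb R^r$. For $\lambda\in V$, write $\lambda_0=x(\lambda)$ and $\lambda_K=(\lambda_1,\dots,\lambda_r)$. Note that $x$ is injective on $F$.

The group $U$ acts on the acyclic complex $\Sigma_x$. So there is an augmentation-preserving $U$-chain map from the Koszul resolution for $U$ to $C_\bullet(\Sigma_x)$. A *fundamental chain* is the image of the top generator under any such map. Evaluating an invariant real $r$-cocycle on it computes the class of that cocycle in $H^r(U,\mathbb R)\cong\mathbb R$.

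For example, let $u_1,\dots,u_r$ be a basis of $U$ and let $a$ be a wall. Then
$$\sum_{\rho\in S_r}\operatorname{sgn}(\rho)\,\big(a,\ u_{\rho(1)}a,\ \dots,\ u_{\rho(1)}\cdots u_{\rho(r)}a\big)$$
is a fundamental chain whenever its simplices lie in $\Sigma_x$.

### 6.2. A uniqueness principle

Suppose $L$ is $U$-stable, and put $\mathbb G_U=U\ltimes L$. Parametrize the fibre of $X$ over $x$ by $\xi=x-z$. The affine map $\lambda\mapsto u\lambda+\mu$ acts on this fibre by $z\mapsto u_0z+\mu_0$.

Let $A\subset F$ be a finite $U$-stable union of cosets of $L$. Let $\mathsf D_A$ be the group of divisors on $\mathbb C$ with closed discrete support contained in $x(A)$. Let $\mathsf M_A$ be the group of real functions that are smooth outside such a set and, near each of its points $z_0$, have the form $d\log|z-z_0|+\text{smooth}$ with $d\in\mathbb Z$. Weierstrass's theorem gives an exact sequence
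$$0\to C^\infty(\mathbb C)\to\mathsf M_A\xrightarrow{\ \operatorname{div}\ }\mathsf D_A\to0.$$

**Lemma 6.** *Let $m\ge2$ satisfy $mA\subset A$. If $\beta\in H^r(\mathbb G_U,\mathsf M_A)$ satisfies $N_m\beta=\beta$ and $\operatorname{div}\beta=0$, then $\beta$ is torsion.*

*Proof.* The de Rham complex along $K$, namely $C^\infty(V)\otimes\bigwedge^\bullet K^*$, resolves $C^\infty(\mathbb C)$. Its terms are $L$-acyclic by a partition of unity. So $H^*(L,C^\infty(\mathbb C))$ is the cohomology of $C^\infty(V/L)\otimes\bigwedge^\bullet K^*$.

The Fourier modes on $V/L$ are indexed by the elements $\kappa\in F$ of the trace dual of $L$. On the mode $\kappa$, the differential is exterior multiplication by $2\pi i\kappa_K$. For $\kappa\ne0$, the number $|\operatorname{Nm}\kappa|$ is bounded below, so $|\kappa_1|\ge C\|\kappa\|^{1-n}$. Contract with the first coordinate vector and divide by $2\pi i\kappa_1$. This is a contracting homotopy on the nonzero modes, and it preserves smoothness.

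Hence $H^q(L,C^\infty(\mathbb C))=\bigwedge^qK^*$. This is a quotient of $H^q(L,\mathbb R)$ and vanishes for $q>r$. By Hochschild–Serre, $\Phi_m(N_m)$ kills $H^r(\mathbb G_U,C^\infty(\mathbb C))$. The class $\beta$ comes from this group, so $\Phi_m(1)\beta=0$. ∎

**Lemma 7.** *Let $A$ be a single coset. Then $H^r(L,\mathsf D_A)\cong\mathbb Z$, generated by $[\operatorname{div}\Gamma^{1_A}]$. The restriction $H^r(\mathbb G_U,\mathsf D_A)\to H^r(L,\mathsf D_A)$ is injective.*

*Proof.* Choose a rank two direct summand $H\subset L$ such that $x(H)$ is a lattice in $\mathbb C$. Cutting $\mathbb C$ into fundamental parallelograms shows that $\mathsf D_A$ is a coinduced $H$-module, with invariants $\mathbb Z[A/H]$. Hence
$$H^q(L,\mathsf D_A)\cong H^q(\mathbb Z^r,\mathbb Z[\mathbb Z^r]).$$
This is $\mathbb Z$ for $q=r$ and zero otherwise. Injectivity follows from Hochschild–Serre.

By Propositions 2 and 4, the connecting maps
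$$H^r(L,\mathsf D_A)\to H^{r+1}(L,\mathcal O^\times(\mathbb C))\to H^n(L,\mathbb Z)$$
send $[\operatorname{div}\Gamma^{1_A}]$ to $\pm1$. So this class is a generator. ∎

### 6.3. An Eisenstein cocycle

Let $A=v+L$ be a $U$-stable coset. Let $\mathfrak H=\mathbb R_{>0}^r\times K$, with coordinates $(y,k)$. Translations and the dilations $\mu_m$ act on $(z,k)\in V$ and fix $y$. A unit $u$ acts on $(z,k)$ by multiplication, and on $y$ by $y_i\mapsto y_i|u_0|/u_i$. By Dirichlet's unit theorem, $U$ acts freely on $\mathbb R_{>0}^r$ and the quotient is a compact torus.

For $\lambda\in A$, put $t_i=y_i(\lambda_i-k_i)$ and $Q_\lambda=|\lambda_0-z|^2+\sum t_i^2$. Treating $z$ as a parameter, define $r$-forms on $\mathfrak H$ by
$$\omega_{\lambda,s}=Q_\lambda^{-(r+s)/2}\,dt_1\wedge\dots\wedge dt_r,\qquad E_s=\sum_{\lambda\in A}\omega_{\lambda,s}\qquad(\operatorname{Re}s>n).$$
Each $\omega_{\lambda,s}$ is closed, being the pull-back of a top-degree form on $\mathbb R^r$. The form $E_s$ is $L$-invariant, and
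$$u^*\omega_{u\lambda,s}=|u_0|^{-s}\omega_{\lambda,s},\qquad\mu_m^*\omega_{m\lambda,s}=m^{-s}\omega_{\lambda,s}.\tag{8}$$

Write $\Gamma_{\rm E}$ for Euler's gamma function. Then
$$\pi^{-\frac{r+s}2}\Gamma_{\rm E}\big(\tfrac{r+s}2\big)E_s=\int_0^\infty\Big(\sum_{\lambda\in A}e^{-\pi\rho Q_\lambda}dt_1\wedge\dots\wedge dt_r\Big)\rho^{\frac{r+s}2}\frac{d\rho}\rho .$$
Apply Poisson summation to the inner sum. The coefficient of a term containing $dy_i$ is odd in $\lambda_i-k_i$, so its zeroth Fourier coefficient vanishes. As $\rho\to0$, the sum is therefore a constant times $\rho^{-n/2}dk_1\wedge\dots\wedge dk_r$, plus an error that is exponentially small with all its derivatives, locally uniformly.

Splitting the integral at $\rho=1$ continues $E_s$ to $\operatorname{Re}s>-r$, with a pole only at $s=2$. The continuation is smooth in $(y,k,z)$ for $(z,k)\notin A$. Near $(z,k)=\lambda\in A$, the difference $E_s-\omega_{\lambda,s}$ is smooth.

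The form $E_0$ is closed. By (8), it is $\mathbb G_U$-invariant, and it is fixed by $N_m$ whenever $(m-1)v\in L$.

Let $\Sigma'$ be the complex of finite subsets of $\mathfrak H$ whose projections to $K$ are generic in the following sense:

- any $\le r+1$ of them are affinely independent;
- the affine span of any $\le r$ of them contains no $\lambda_K$ with $\lambda\in F$.

A cone point for a finite subcomplex only has to avoid countably many proper affine subspaces. So $\Sigma'$ is acyclic. For an oriented $r$-simplex $\Delta$ of $\Sigma'$, viewed as a straight simplex in $\mathfrak H$, set
$$g_\Delta(z)=-\frac{\Gamma_{\rm E}(r/2)}{2\pi^{r/2}}\int_\Delta E_0 .$$

**Lemma 8.** *The cochain $g$ is a $\mathbb G_U$-invariant cocycle with values in $\mathsf M_A$. It is fixed by $N_m$ when $(m-1)v\in L$. Its divisor class generates $H^r(L,\mathsf D_A)$.*

*Proof.* All the actions on $\mathfrak H$ are affine, so the invariance statements follow from those for $E_0$. Stokes' theorem gives the cocycle identity for $z\notin x(A)$, and continuity gives it in general.

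The function $g_\Delta$ can be singular only at points $\lambda_0$ for which $\lambda_K$ lies in the projection of $\Delta$. These form a closed discrete set. For such a $\lambda$, the map $t:\Delta\to\mathbb R^r$ has exactly one zero, which is interior and nondegenerate. The unit sphere in $\mathbb R^r$ has volume $2\pi^{r/2}/\Gamma_{\rm E}(r/2)$, and for small $b>0$,
$$\int_0^R\frac{\rho^{r-1}\,d\rho}{(b^2+\rho^2)^{r/2}}=-\log b+(\text{a convergent power series in }b^2).$$
Thus $g_\Delta=\pm\log|z-\lambda_0|+\text{smooth}$ near $\lambda_0$. The sign is $(-1)^r$ times the orientation of the projection of $\Delta$. In particular, $g_\Delta\in\mathsf M_A$.

For the last assertion, it suffices to find a homomorphism $H^r(L,\mathsf D_A)\to\mathbb Z$ with value $\pm1$ on $\operatorname{div}g$. Choose a fine $L$-invariant triangulation of $V$ with generic vertices. Its chains form a free resolution of $\mathbb Z$. It maps equivariantly to $\Sigma'$ by $\lambda\mapsto((1,\dots,1),\lambda_K)$.

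Let $\widetilde K$ be a locally finite simplicial $r$-cycle obtained by simplicial approximation of $K\subset V$. It stays within bounded distance of $K$. If $\beta$ is an equivariant $\mathsf D_A$-valued cochain, take the multiplicity of its values at $x(v)$. The resulting integer cochain is nonzero on only finitely many simplices within any fixed distance of $K$. This holds because there are finitely many $L$-orbits of simplices and divisors have discrete support.

Evaluation on $\widetilde K$ therefore defines a homomorphism $H^r(L,\mathsf D_A)\to\mathbb Z$. On $\operatorname{div}g$ it gives, up to sign, the degree of the projection $\widetilde K\to K$. That degree is one, since the approximation followed by the projection is at bounded distance from the identity of $K$. ∎

### 6.4. Proof of Theorem D

Both sides of the first formula are additive in $f$. Both are multiplied by the index when $U$ is replaced by a subgroup. So we may assume that $f=1_A$, where $A=v+L$ is $U$-stable, $L$ is an integer multiple of $\mathcal O_F$, and $0\notin A$.

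By Lemmas 7 and 8,
$$[\operatorname{div}\Gamma^{1_A}]=\pm[\operatorname{div}g]\quad\text{in }H^r(\mathbb G_U,\mathsf D_A).$$
The sign is the same for all such $A$, because both constructions commute with translations and dilations. Choose $m\ge2$ with $(m-1)v\in L$. By (6) and Lemmas 6 and 8, the class $[\log\|\Gamma^{1_A}\|]\mp[g]$ is torsion.

Evaluation at $z=0$ is a $U$-invariant homomorphism $\mathsf M_A\to\mathbb R$, since $0\notin x(A)$. The value of $g(0)$ on the fundamental class of $U$ is the period of a smooth closed form on $\mathfrak H/U$. We may compute it on the torus $k=0$. This gives
$$\sum_\sigma m_\sigma\log\|\Gamma^{1_A}_\sigma(0,x)\|^2=\pm\frac{\Gamma_{\rm E}(r/2)}{\pi^{r/2}}\int_{\mathbb R_{>0}^r/U}E_0\big|_{z=0,\,k=0}.\tag{9}$$

For $I\subset\{1,\dots,r\}$, put
$$\zeta_I(s)=\sum_{\lambda\in A/U}|\operatorname{Nm}\lambda|^{-s}\prod_{i\in I}\operatorname{sgn}\lambda_i .$$
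Write $\zeta_{\rm sgn}$ for the case $I=\{1,\dots,r\}$.

A unit $u$ multiplies $y_1\cdots y_r$ by $|u_0|^n$. By (8), the form $(y_1\cdots y_r)^{s/n}E_s$ is therefore $U$-invariant. For $\operatorname{Re}s>n$, unfold its integral and substitute $b_i=y_i|\lambda_i|/|\lambda_0|$:
$$\int_{\mathbb R_{>0}^r/U}(y_1\cdots y_r)^{s/n}E_s\big|_{z=0,\,k=0}=\zeta_{\rm sgn}(s/n)\int_{\mathbb R_{>0}^r}\frac{(b_1\cdots b_r)^{s/n}\,db}{(1+|b|^2)^{(r+s)/2}} .$$
The last integral is a Dirichlet integral, equal to
$$2^{-r}\,\frac{\Gamma_{\rm E}(\frac12+\frac s{2n})^r\,\Gamma_{\rm E}(\frac sn)}{\Gamma_{\rm E}(\frac{r+s}2)} .$$
Continue analytically to $s=0$. The left side is holomorphic there, so $\zeta_{\rm sgn}(0)=0$, and the right side of (9) equals $\pm2^{-r}\zeta'_{\rm sgn}(0)$.

By Hecke's integral representation [Ne, Ch. VII], the function
$$\Gamma_{\rm E}(s)\,\Gamma_{\rm E}\big(\tfrac{s+1}2\big)^{|I|}\,\Gamma_{\rm E}\big(\tfrac s2\big)^{r-|I|}\,\zeta_I(s)$$
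is, up to an exponential factor, the Mellin transform of a theta series averaged over the torus of units. That series has no constant term, since $0\notin A$. So the function is holomorphic at $s=0$. Hence $\zeta_I$ vanishes to order at least two there when $|I|<r$.

Since $\zeta(1_A,s)=2^{-r}\sum_I\zeta_I(s)$, we obtain
$$\zeta(1_A,0)=0,\qquad\zeta'(1_A,0)=2^{-r}\zeta'_{\rm sgn}(0).\tag{10}$$
This proves the first formula.

For the second, let $L$ and $v$ be as in the statement, and put $A=c^{-1}L$. The point $(w,x)=(x(v),x)$ lies on no $Z_\lambda$ with $\lambda\in A$. It is fixed by the copy $\{\lambda\mapsto u(\lambda+v)-v\}$ of $U$ in $\mathbb G$. Restriction and evaluation therefore define ${}_c\vartheta(v)\in H^r(U,\mathbb C^\times)$.

The sheaf on $\mathbb C$ with global sections $\mathsf M_A$ is acyclic, being an extension of two soft sheaves. So restriction to the fibre gives a class $\log|{}_c\Theta|\in H^r(\mathbb G_U,\mathsf M_A)$. It has the same divisor class as $[\log\|\Gamma^{f_c}\|]$, and both are fixed by $N_m$ for $m$ prime to $c$. By Lemma 6 they agree up to torsion. Evaluate at $(x(v),x)$, translate by $v$, and apply the first formula. ∎

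## 7. Proof of Corollary E

Put $L=\mathfrak f\mathfrak b^{-1}$, $L'=\mathfrak a^{-1}L$ and $f=p\,1_{1+L}-1_{1+L'}$. Then $f(0)=0$. Let $U$ be the group of totally positive units congruent to $1$ modulo $\mathfrak f$. We have
$$\zeta_{\mathfrak f}(\mathfrak b,s)=\operatorname{Nm}(\mathfrak b)^{-s}\zeta(1_{1+L},s),$$
and similarly for $\mathfrak{ab}$ and $L'$. By (10), the left side of the corollary is $\zeta'(f,0)$. We choose a fundamental chain on which the metric is trivial.

Let $\chi:L'\to\mathbb F_p$ have kernel $L$. Put $W=\operatorname{Hom}(L',\mathbb F_p)/\mathbb F_p\chi$, which has dimension $r+1$. Call a simplex of $\Sigma_x$ *good* if its linear parts are integral on $L'$ and independent in $W$. The good simplices form a $U$-stable subcomplex.

This subcomplex has no reduced homology in degrees $<r$. To see this, let $\Sigma_0$ be a finite good subcomplex. By Lemma 1, there are new walls $b_0,\dots,b_r$, with linear parts integral on $L'$ and giving a basis of $W$, such that $\sigma\cup\{b_0,\dots,b_r\}\in\Sigma_x$ for every $\sigma\in\Sigma_0$.

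The good subsets of $\sigma\cup\{b_0,\dots,b_r\}$ form the independence complex of a matroid of rank $r+1$. Such a complex has no reduced homology in degrees $<r$ [Bj]. These complexes carry both the inclusion of $\Sigma_0$ and the constant map to $b_0$. The acyclic carrier argument gives a chain homotopy between the two maps in degrees $<r$, which proves the assertion.

The chain map of §6.1 can therefore be chosen with good values. So $U$ has a fundamental chain consisting of good simplices.

Let $\sigma$ be a good $r$-simplex, and let $\gamma'$ be the primitive vector of $L'$ on its directed line. The linear parts of $\sigma$, together with $\chi$, span $\operatorname{Hom}(L',\mathbb F_p)$. Hence $\chi(\gamma')\ne0$. With $\gamma=p\gamma'$, the map
$$(1+L)/\mathbb Z\gamma\to(1+L')/\mathbb Z\gamma'$$
is then a bijection.

Apply (4) and (5), using $\gamma$ for $1+L$ and $\gamma'$ for $1+L'$, with the same $\alpha_j\in L$. Since $B_{n-1,n}$ is homogeneous of degree one, we get
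$$h^f_\sigma=1,\qquad\Gamma^f_\sigma=\prod_{\lambda\in(\Pi\cap(1+L))/\mathbb Z\gamma}\frac{G_r(z_\lambda;\boldsymbol\tau)^p}{G_r(pz_\lambda;p\boldsymbol\tau)} .$$
At $(0,x)$, all arguments lie in $x(F)$. Now apply Theorem D, absorbing signs by the identity $G_r(-z;-\boldsymbol\tau)=G_r(z;\boldsymbol\tau)^{-1}$, which is the effect of reversing $\gamma$ in §3. ∎
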